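# A geometric lemma on smoothed convex bodies, decay of functions with vanishing moments, and approximation by polynomials of logarithmic degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimension-free inequalities, such as those of Nazarov, Sodin and Volberg, tell us how polynomials of low degree behave on a convex body. We ask which functions are close to such polynomials, and show that all Lipschitz functions are, with degree of order $\log n$.

More precisely, let $\mu$ be a log-concave probability measure in $\mathbb R^n$ with covariance at most the identity, and let $1\le p<2$. Then every $f$ is within $\varepsilon\|\nabla f\|_{L^2(\mu)}$, in $L^p(\mu)$, of a polynomial of degree $C(\varepsilon,p)\log 2n$. Neither the order $\log n$ nor the range of $p$ can be improved. Our bound for $C(\varepsilon,p)$ is probably not sharp. For measures more log-concave than the Gaussian one, we obtain a dimension-free estimate with the best possible constant.

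The only deep result used without proof is the recently established Kannan–Lovász–Simonovits inequality.

## §1. The geometric lemma on flat points

Call a log-concave probability measure $\mu$ in $\mathbb R^n$ *normalized* if it has a density, compact support, barycenter $0$, and covariance at most $I$. The normalized volume of an isotropic convex body is the example to keep in mind.

Let $X$ have law $\mu$ and let $G$ be an independent standard Gaussian vector. For $s>0$, denote by $\mu_s=e^{-V}dy$ the law of $Y=X+\sqrt s\,G$. The conditional law of $X$ given $Y=y$ is
$$d\mu^y(x)=\operatorname{const}\cdot e^{-|x-y|^2/2s}\,d\mu(x).$$
Let $b(y)$ and $A(y)$ be its barycenter and covariance matrix, and put $m(y)=y+b(y)$. We say that $y$ is *flat* if $\|A(y)\|>\sqrt s$. The letters $C,c,C_1,c_0,c_1$ stand for positive absolute constants.

**Proposition:** *Let $\mu$ be normalized, let $R\ge2$, and put $H=R^{CR^2}\log 2n$. There is a set $\mathcal Z$ of at most $e^H$ vectors in the unit ball with the following property. For every $s\ge H$ there is a set $E_s$ with $\mu_s(E_s)\le 2e^{-R^2s/4}$ such that each flat point $y\notin E_s$ satisfies*
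$$\langle v,m(y)\rangle>c_0s\qquad\text{for some }v\in\mathcal Z .$$

**Remark:** Differentiation gives
$$\nabla V=\frac{y-b}{s},\qquad \nabla b=\frac As,\qquad B:=\nabla^2V=\frac1s\Bigl(I-\frac As\Bigr).\tag1$$
So, away from the flat points, $V$ is almost as convex as the potential of $\sqrt s\,G$. For measures with exponential tails, the flat points may have measure as large as $e^{-Cs}$, and that is too large for our purposes. The proposition says that, up to a much smaller set, they are all detected by $(2n)^{C(R)}$ linear functionals.

We shall use two classical facts. The first is the Brascamp–Lieb inequality
$$\operatorname{Var}_{\mu^y}f\le s\int|\nabla f|^2d\mu^y.\tag2$$
It gives $0\le A\le sI$. Hence $0\le B\le I/s$, and $m$ is a diffeomorphism of $\mathbb R^n$, being the gradient of a function whose Hessian lies between $I$ and $2I$.

The second is the comparison of moments of a real log-concave random variable $\xi$:
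$$\|\xi\|_j\le C_1\frac jM\|\xi\|_M\qquad(j\ge M\ge1).\tag3$$
Expanding the exponential, we get from (3) a constant $c_1\le 1$ such that
$$\|\xi\|_M\le c_1M\quad\Longrightarrow\quad \mathbb Ee^{|\xi|}\le e^M .\tag4$$
In particular, $\mathbb Ee^{\langle z,X\rangle}\le e^2$ for $|z|\le2c_1$.

The directions in the proposition come from the next statement, which is proved in the Appendix.

**Lemma:** *Let $\mu$ be normalized, let $M\ge4$ be an even integer, and put $H_M=M^{CM}\log 2n$. There is a symmetric set $\mathcal Z$ of at most $e^{H_M}$ vectors in the unit ball such that, for every $s\ge H_M$, the points $y$ satisfying*
$$\bigl\|\langle u,x-b(y)\rangle\bigr\|_{L^M(\mu^y)}\le7\sqrt M\,|u|+C_1M\max_{v\in\mathcal Z}\langle v,u\rangle\qquad\text{for all }u\in\mathbb R^n\tag5$$
*have $\mu_s$-measure at least $3/4$.*

**Proof of the proposition:** Put $c_0=c_1/(8C_1)$. Let $M$ be the least even integer with $7\sqrt M(2R+1)\le c_1M/2$, so that $M\le CR^2$. Take $\mathcal Z$ from the lemma and write $\|u\|_*=\max_{v\in\mathcal Z}\langle v,u\rangle$. This is a seminorm, and $\|u\|_*\le|u|$.

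Call a point $y_0$ *good* if it satisfies (5) and $\|m(y_0)\|_*\le c_0s$. For $|z|\le c_1$, the Cauchy–Schwarz and Jensen inequalities give
$$\mathbb Ee^{\langle z,m(Y)\rangle}\le\bigl(\mathbb Ee^{2\langle z,Y\rangle}\,\mathbb Ee^{2\langle z,X\rangle}\bigr)^{1/2}\le e^{2+s|z|^2}.$$
Taking $z=c_0v/2$, we see that $\|m(Y)\|_*>c_0s$ with probability at most $|\mathcal Z|e^{2-c_0^2s/4}$. If the constant in the definition of $H$ is large enough, the good points therefore have measure at least $1/2$.

**Claim:** *Let $y_0$ be good and let $\xi=(m(y)-m(y_0))/s$. If $|\xi|\le2R$ and $\|\xi\|_*\le2c_0$, then $y$ is not flat and*
$$|\nabla V(y)-\nabla V(y_0)-\xi|\le1 .$$

**Proof of the claim:** Consider the non-negative convex function
$$K(u)=\log\int e^{\langle u,x-b(y_0)\rangle}d\mu^{y_0}(x).$$
If $|u-\xi|\le2c_0$, the right side of (5) is at most $7\sqrt M(2R+1)+4c_0C_1M\le c_1M$. By (4), $K\le M$ on this ball.

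Put $\zeta=(y-y_0)/s$. Since $\mu^y$ is proportional to $e^{\langle\zeta,x\rangle}\mu^{y_0}$, we have $b(y)-b(y_0)=\nabla K(\zeta)$, and so $s\zeta+\nabla K(\zeta)=s\xi$. This means that $\zeta$ minimizes $K(u)+\frac s2|u-\xi|^2$. Comparing with $u=\xi$, we get
$$|\zeta-\xi|\le\sqrt{2M/s}\le c_0 .$$
By (1), $\nabla V(y)-\nabla V(y_0)=2\zeta-\xi$, and the second assertion follows.

Next, for a unit vector $u$,
$$\int e^{\pm c_0\langle u,x-b(y_0)\rangle}d\mu^y=e^{K(\zeta\pm c_0u)-K(\zeta)}\le e^M .$$
By Jensen's inequality, the $L^1(\mu^y)$-norm of $\langle u,x-b(y_0)\rangle$ is at most $(M+1)/c_0$. Now (3) gives $\|A(y)\|\le CM^2\le\sqrt s$. $\square$

Let $E_s$ consist of those $y$ for which $|\nabla V(y)-\nabla V(y_0)|\ge R$ for every good $y_0$. Since $0\le\nabla^2V\le I/s$, we have the standard inequality
$$V(y)\ge V(a)+\langle\nabla V(a),y-a\rangle+\tfrac s2|\nabla V(y)-\nabla V(a)|^2 .$$
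Write it for $y\in E_s$ and for a good $y_0$, both times with $a=(y+y_0)/2$, and add. We obtain $V(y)+V(y_0)-2V(a)\ge sR^2/4$. The Prékopa–Leindler inequality now yields $\frac12\mu_s(E_s)\le e^{-R^2s/4}$.

Finally, suppose that $y\notin E_s$ and $\|m(y)\|_*\le c_0s$. We must show that $y$ is not flat. Choose a good $y_0$ with $|\nabla V(y)-\nabla V(y_0)|<R$ and define $\xi$ as in the claim. Then $\|\xi\|_*\le2c_0$, so it is enough to check that $|\xi|\le2R$.

Assume the contrary. Put $\omega=\xi/|\xi|$ and $y_t=m^{-1}(m(y_0)+st\omega)$ for $0\le t\le|\xi|$. The function $t\mapsto\langle\nabla V(y_t)-\nabla V(y_0),\omega\rangle$ has derivative
$$\bigl\langle(I-A/s)(I+A/s)^{-1}\omega,\omega\bigr\rangle\ge0 .$$
By the claim, its value at $t=2R$ is at least $2R-1\ge R$. Its value at $t=|\xi|$ is less than $R$, which is a contradiction. $\square$

## §2. Decay estimates for functions with vanishing moments

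In this section $\mu$ is a compactly supported log-concave probability measure with a density and with barycenter $0$. For a bounded function $g$, put
$$Q_sg(y)=\int g\,d\mu^y .$$
The operator $Q_s$ is a contraction from $L^r(\mu)$ to $L^r(\mu_s)$ for every $r\ge1$, and it is injective. Since $\nabla Q_sg=\frac1s\int g(x)(x-b)\,d\mu^y$, inequality (2) gives
$$|\nabla Q_sg|^2\le\tfrac1s\,Q_s(g^2),\qquad|\nabla Q_sg|^2\le Q_s(|\nabla g|^2).\tag6$$
Let $L=\Delta-\langle\nabla V,\nabla\rangle$. Norms and scalar products of functions of $y$ are taken in $L^2(\mu_s)$.

**Convexity identity:** *Fix $z_0,w\in\mathbb R^n$. Put $u=Q_s\bigl(e^{\langle z_0+sw,x\rangle}g\bigr)$ and $N(s)=\|u\|^2$. Let*
$$Su=\tfrac12Lu+\varphi u,\qquad\varphi=\langle w,y-\tfrac s2\nabla V\rangle .$$
*Then $N'=2\langle Su,u\rangle$ and*
$$N''=4\|Su\|^2+\int\bigl\langle B(\nabla u+suw),\nabla u+suw\bigr\rangle\,d\mu_s-2s|w|^2N.\tag7$$

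**Proof:** All the functions below grow at most polynomially in $y$, together with their derivatives, and $\mu_s$ has Gaussian tails. So we may differentiate under the integral sign and integrate by parts.

Put $D=\partial_s+\frac12\langle\nabla V,\nabla\rangle$. The heat equation for $e^{-V}$ reads $\partial_sV=\frac12(\Delta V-|\nabla V|^2)$. Hence
$$\frac d{ds}\int F\,d\mu_s=\int DF\,d\mu_s,\qquad D\nabla F=\nabla DF-\tfrac12B\nabla F,\qquad D\varphi=-\tfrac s4L\partial_wV .$$
For a fixed function $h$, we have $DQ_sh=\frac12LQ_sh$ and $Q_s(\langle w,x\rangle h)=\langle w,b\rangle Q_sh+s\partial_wQ_sh$. Together with (1), this gives
$$Du=Su+Tu,\qquad Tu=s\bigl(\partial_wu-\tfrac12u\,\partial_wV\bigr).$$
The operator $S$ is symmetric and $T$ is antisymmetric. Therefore
$$N'=2\langle Su,u\rangle=\int(2\varphi u^2-|\nabla u|^2)\,d\mu_s .$$
Differentiating once more, we get
$$N''=\int\langle B\nabla u,\nabla u\rangle\,d\mu_s+4\|Su\|^2+2\langle Lu,Tu\rangle+4\langle\varphi u,Tu\rangle+2\int u^2D\varphi\,d\mu_s .$$
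Using $\nabla Tu=T\nabla u-\frac s2uBw$ and integrating by parts, we find
$$\begin{aligned}
2\langle Lu,Tu\rangle&=s\int u\langle Bw,\nabla u\rangle\,d\mu_s,\\
4\langle\varphi u,Tu\rangle&=-2s\int u^2\partial_w\varphi\,d\mu_s=\int u^2\bigl(s^2\langle Bw,w\rangle-2s|w|^2\bigr)d\mu_s,\\
2\int u^2D\varphi\,d\mu_s&=s\int u\langle Bw,\nabla u\rangle\,d\mu_s .
\end{aligned}$$
These terms complete the square in (7). $\square$

**Remark:** The case $w=0$, and the resulting logarithmic convexity, go back to Klartag and Putterman [HF1]. The use of moving weights together with the splitting $S+T$ is borrowed from the theory of unique continuation; see Escauriaza, Kenig, Ponce and Vega [HF2].

From now on, $g\neq0$, $\|g\|_{L^2(\mu)}\le1$, and
$$q(s)=\|Q_sg\|^2,\qquad\ell(s)=-\log q(s).$$
By the Cauchy–Schwarz inequality, $(N')^2\le4\|Su\|^2N$. So the identity with $w=0$ gives
$$\ell'=\frac{\|\nabla Q_sg\|^2}{q},\qquad-\ell''\ge\frac1q\int\langle B\nabla Q_sg,\nabla Q_sg\rangle\,d\mu_s.\tag8$$
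Thus $\ell$ is non-negative, non-decreasing and concave. We shall often use the consequences that $\ell(s)/s$ does not increase and that $s\ell'(s)\le\ell(s)$.

**Observation:** *If $g$ is orthogonal in $L^2(\mu)$ to all polynomials of degree at most $d$, then*
$$\ell(s)\ge(d+1)\log s-O(1)\qquad\text{as }s\to\infty.\tag9$$

Indeed, let $\gamma_s$ be the density of $\sqrt s\,G$. By Jensen's inequality, $e^{-V}\ge e^{-\mathbb E|X|^2/2s}\gamma_s$. Hence
$$q(s)\le e^{\mathbb E|X|^2/2s}\iint e^{\langle x,x'\rangle/s}g(x)g(x')\,d\mu(x)\,d\mu(x')=O(s^{-d-1}).\qquad\square$$

The constant in (9) depends on everything, including the dimension. Our task is to carry this information from $s=\infty$ down to $s=1$. Inequality (8) does it as long as $\nabla Q_sg$ avoids the flat points, and the next estimate lets us control its mass there.

**Weighted gradient estimate:** *For $s>1$ and $|z|\le1$,*
$$\int|\nabla Q_sg|^2e^{\langle z,m\rangle}d\mu_s\le2e^{3s|z|^2}\,\bigl\|e^{2\langle z,x\rangle}g\bigr\|_{L^2(\mu)}\,q(2s-2)^{1/2}.\tag{10}$$

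**Proof:** By (7), the function $\log N(s)+|w|^2s^3/3$ is convex. Apply this on $(0,2a]$ with $z_0=2z$ and $w=-z/a$. Writing $\tilde u=Q_s(e^{\langle z,x\rangle}g)$ and $\tilde q(s)=\|\tilde u\|^2$, we get
$$\tilde q(a)\le e^{a|z|^2}\,\bigl\|e^{2\langle z,x\rangle}g\bigr\|_{L^2(\mu)}\,q(2a)^{1/2}.\tag{11}$$
The function $\tilde q$ is convex and $\tilde q\,'=-\|\nabla\tilde u\|^2$. Hence $\|\tilde u\|^2+\|\nabla\tilde u\|^2\le\tilde q(s-1)$.

Put $y'=y+sz$. Then $\tilde u(y)=k(y)\,Q_sg(y')$, where
$$k(y)=\int e^{\langle z,x\rangle}d\mu^y=e^{\langle z,y'\rangle-s|z|^2/2}\,e^{V(y)-V(y')}.$$
Since $b$ is $1$-Lipschitz, $|\nabla\log k|=|b(y')-b(y)|/s\le1$. Therefore
$$k(y)\,|\nabla Q_sg(y')|\le|\nabla\tilde u(y)|+|\tilde u(y)| .$$
By Jensen's inequality, $k(y)\ge e^{\langle z,b(y)\rangle}\ge e^{\langle z,b(y')\rangle-s|z|^2}$. Multiplying this by the formula for $k$, we obtain
$$k(y)^2e^{-V(y)}\ge e^{\langle z,m(y')\rangle-3s|z|^2/2}\,e^{-V(y')}.$$
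So the left side of (10) is at most $2e^{3s|z|^2/2}\,\tilde q(s-1)$. Now use (11) with $a=s-1$. $\square$

**Decay estimate:** *Let $\mu$ be normalized, $2<r\le\infty$, and $\Lambda\ge2$. Let $g$ be bounded, with $\|g\|_{L^r(\mu)}\le1$, and orthogonal to all polynomials of degree at most $d$. If $d\ge\Lambda^{C_r\Lambda}\log2n$, where $C_r$ depends only on $r$, then*
$$\|Q_sg\|^2\le e^{-\Lambda s}\qquad(0<s\le1).$$

**Proof:** Put
$$R^2=\frac{4(\Lambda+1)}{1-2/r},\qquad\eta=\min\Bigl\{\frac{c_0}6,\ \frac{c_1}2\Bigl(1-\frac2r\Bigr)\Bigr\},\qquad\delta=\frac{\eta c_0}8 .$$
Note that $\delta$ does not depend on $\Lambda$. Take $H$ and $\mathcal Z$ from the proposition of §1. Choose $s_*\ge\max\{H,4,\delta^{-2}\}$ so that
$$6|\mathcal Z|e^\Lambda+2\le e^{2\delta s_*}\qquad\text{and}\qquad\int_{s_*}^\infty e^{-\delta s}ds\le1 .$$
This can be done with $s_*\le\Lambda^{C'_r\Lambda}\log2n$.

**Claim:** *Let $s\ge s_*$ and $0\le\lambda\le\Lambda$. If $\ell(2s)\ge2\lambda s$ and $\ell(s)\le(\lambda+\delta)s$, then*
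$$s\ell''(s)+(1-s^{-1/2})\,\ell'(s)\le e^{-\delta s}.\tag{12}$$

**Proof of the claim:** We estimate the integral of $|\nabla Q_sg|^2$ over the flat points. By (6) and Hölder's inequality, the set $E_s$ contributes at most
$$\mu_s(E_s)^{1-2/r}\le2e^{-(\Lambda+1)s}\le2e^{-(\lambda+4\delta)s}.$$
For $v\in\mathcal Z$, apply (10) with $z=\eta v$. By Hölder's inequality and (4), $\|e^{2\langle z,x\rangle}g\|_{L^2(\mu)}\le e$. Also, $q(2s-2)^{1/2}\le e^{-\lambda(s-1)}$. So the set $\{\langle v,m\rangle>c_0s\}$ contributes at most
$$2e\cdot e^{(3\eta^2-\eta c_0)s}\,e^{-\lambda(s-1)}\le6e^\Lambda e^{-(\lambda+4\delta)s}.$$
By the proposition, all the flat points together contribute at most $e^{-(\lambda+2\delta)s}\le e^{-\delta s}q(s)$. At the remaining points, $sB\ge(1-s^{-1/2})I$. Now (12) follows from (8). $\square$

**Step 1:** *If $a\ge s_*$ and $d\ge15a$, then $\ell(a)\ge\delta a$.*

Otherwise $\ell(s)<\delta s$ for all $s\ge a$, and the claim applies to all these $s$ with $\lambda=0$. For $\nu(s)=s\ell'(s)$ it gives $\nu'\le s^{-3/2}\nu+e^{-\delta s}$. By Gronwall's inequality,
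$$\nu(s)\le e^2(\nu(a)+1)\le e^2(\delta a+1)\le15a\le d\qquad(s\ge a).$$
This contradicts (9).

**Step 2:** *If $a\ge s_*$, $\delta\le\lambda\le\Lambda$ and $\ell(128a)\ge128\lambda a$, then $\ell(a)\ge(\lambda+\delta)a$.*

Otherwise the claim applies to all $s\in[a,64a]$ and gives $(\sqrt s\,\ell')'\le e^{-\delta s}$. Since $\ell'(a)\le\ell(a)/a\le2\lambda$, on this interval we have
$$\sqrt s\,\ell'(s)\le2\lambda\sqrt a+1\le3\lambda\sqrt a .$$
Integrating, we get $\ell(64a)\le2\lambda a+42\lambda a<64\lambda a$. This is impossible, because $\ell(s)/s$ does not increase.

Now let $J=\lceil\Lambda/\delta\rceil$. If $C_r$ is large enough, Step 1 applies with $a=128^{J-1}s_*$. After $J-1$ applications of Step 2, we arrive at $\ell(s_*)\ge J\delta s_*\ge\Lambda s_*$. Hence $\ell(s)\ge\Lambda s$ for all $s\le s_*$. $\square$

## §3. Approximation by polynomials of logarithmic degree

Here and in the Appendix we use the Kannan–Lovász–Simonovits inequality. It was conjectured in [KL1] and proved in the recent preprints [KL2], [KL3], [KL4]. It states that, for every log-concave probability measure $\nu$ and every locally Lipschitz $f$,
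$$\operatorname{Var}_\nu f\le C\,\|\operatorname{Cov}\nu\|\int|\nabla f|^2d\nu.\tag{KLS}$$

**Theorem (logarithmic degree suffices):** *Let $\mu$ be a probability measure in $\mathbb R^n$ with a log-concave density and with covariance at most $I$. Let $1\le p<2$ and $0<\varepsilon\le1/2$. For every locally Lipschitz $f$ there is a polynomial $P$ such that*
$$\|f-P\|_{L^p(\mu)}\le\varepsilon\,\|\nabla f\|_{L^2(\mu)},\qquad\deg P\le(1/\varepsilon)^{C_p/\varepsilon^2}\log2n,$$
*where $C_p$ depends only on $p$.*

**Proof:** We may assume that $\mu$ is normalized. Indeed, restrict $\mu$ to larger and larger balls. The restrictions become normalized after a translation and a dilation by a factor tending to $1$. The corresponding polynomials have bounded degrees and bounded $L^1$-norms on a fixed ball, so a subsequence converges, and Fatou's lemma applies. We may also assume that $\int f\,d\mu=0$.

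Put $r=p/(p-1)>2$. By duality, the distance in $L^p(\mu)$ from $f$ to the polynomials of degree at most $d$ equals $\int fg\,d\mu$ for some $g$ that is orthogonal to these polynomials and has $\|g\|_{L^r(\mu)}\le1$. This $g$ is bounded: for $p>1$, $|g|$ is a multiple of $|f-P|^{p-1}$, where $P$ is the best approximation.

Write $f_s=Q_sf$ and $g_s=Q_sg$. By (2),
$$\Bigl|\int fg\,d\mu-\langle f_s,g_s\rangle\Bigr|=\bigl|\mathbb E\operatorname{Cov}_{\mu^Y}(f,g)\bigr|\le\sqrt s\,\|\nabla f\|_{L^2(\mu)},$$
which tends to $0$ as $s\to0$. Also, $\frac d{ds}\langle f_s,g_s\rangle=\langle Lf_s,g_s\rangle$. Hence, for every $a>0$,
$$\int fg\,d\mu=\langle f_a,g_a\rangle-\int_0^a\langle Lf_s,g_s\rangle\,ds.\tag{13}$$
Identity (7) with $w=0$ reads
$$-\frac d{ds}\|\nabla f_s\|^2=\|Lf_s\|^2+\int\langle B\nabla f_s,\nabla f_s\rangle\,d\mu_s.\tag{14}$$
Together with (6), it gives $\int_0^\infty\|Lf_s\|^2ds\le\|\nabla f\|^2_{L^2(\mu)}$. By (KLS), $\|f_1\|\le C\|\nabla f\|_{L^2(\mu)}$. Taking $a=1$ in (13) and using the decay estimate, we obtain
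$$\int fg\,d\mu\le\bigl(Ce^{-\Lambda/2}+\Lambda^{-1/2}\bigr)\|\nabla f\|_{L^2(\mu)}$$as soon as $d\ge\Lambda^{C_r\Lambda}\log2n$. Choose $\Lambda=C/\varepsilon^2$. $\square$

**Corollary (matching moments):** *Let $\mu$ be as in the theorem, and let $\nu\le K\mu$ be a probability measure with the same moments as $\mu$ up to degree $(1/\varepsilon)^{C/\varepsilon^2}\log2n$. Then the Kantorovich distance $W_1(\mu,\nu)$ is at most $K\varepsilon$.*

Indeed, for a $1$-Lipschitz $f$ we have $\int f\,d(\nu-\mu)=\int(f-P)\,d(\nu-\mu)\le K\varepsilon$. $\square$

**Corollary (sets of bounded perimeter are nearly sublevel sets):** *Let $\mu$ be the normalized volume of an isotropic convex body $\mathcal F$. Let $\mathcal E\subset\mathcal F$ be a closed set whose $t$-neighborhoods $\mathcal E_t$ satisfy*
$$\liminf_{t\to0}\frac{\mu(\mathcal E_t\setminus\mathcal E)}t\le\Gamma .$$
*Then there is a polynomial $P$ of degree at most $C(\Gamma,\varepsilon)\log2n$ with $\mu\bigl(\mathcal E\,\triangle\,\{P\le0\}\bigr)\le\varepsilon$.*

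**Proof of the corollary:** The $L^1$ version of (2), due to Bakry and Ledoux [HF3], says that
$$\int|f-Q_sf(y)|\,d\mu^y\le C\sqrt s\int|\nabla f|\,d\mu^y .$$
Let $0\le f\le1$, and let $g$ be as in the decay estimate with $r=\infty$. Then, for $s\le1$,
$$\int fg\,d\mu=\mathbb E\operatorname{Cov}_{\mu^Y}(f,g)+\langle f_s,g_s\rangle\le C\sqrt s\int|\nabla f|\,d\mu+e^{-\Lambda s/2}.$$
Take $f=(1-\operatorname{dist}(x,\mathcal E)/t)_+$ and let $t\to0$. By duality, some polynomial $P_0$ of degree at most $d$ satisfies
$$\|1_{\mathcal E}-P_0\|_{L^1(\mu)}\le C\Gamma\sqrt s+e^{-\Lambda s/2}.$$
Choose $s$, and then $\Lambda$, to make this at most $\varepsilon/2$, and put $P=\frac12-P_0$. $\square$

If the measure is uniformly log-concave, §1 is not needed and the dimension drops out.

**Theorem (a sharp dimension-free estimate):** *Let $d\mu=e^{-W}dx$ be a probability measure with $W(x)-|x|^2/2$ convex (the value $+\infty$ is allowed). Then, for every $d\ge0$ and every locally Lipschitz $f$,*
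$$\inf_{\deg P\le d}\int|f-P|^2d\mu\le\frac1{d+1}\int|\nabla f|^2d\mu .$$
*Equality holds for the Gaussian measure and the Hermite polynomials of degree $d+1$.*

**Proof:** As before, we may assume that $\mu$ has compact support and barycenter $0$. We must estimate $\int fg\,d\mu$ for a bounded $g$ of norm $1$ in $L^2(\mu)$ that is orthogonal to the polynomials of degree at most $d$.

The Brascamp–Lieb inequality now gives $A\le\frac s{1+s}I$, that is, $B\ge I/(1+s)$. By (8), $(1+s)\ell'(s)$ does not increase. By (9), it is therefore at least $d+1$ everywhere. Thus $q(s)\le(1+s)^{-d-1}$.

Similarly, (14) gives $\bigl((1+s)\|\nabla f_s\|^2\bigr)'\le-(1+s)\|Lf_s\|^2$. Letting $a\to\infty$ in (13), we get
$$\int fg\,d\mu\le\Bigl(\int_0^\infty(1+s)\|Lf_s\|^2ds\Bigr)^{1/2}\Bigl(\int_0^\infty\frac{q(s)}{1+s}\,ds\Bigr)^{1/2}\le\frac{\|\nabla f\|_{L^2(\mu)}}{\sqrt{d+1}}.\qquad\square$$

For general log-concave measures, the logarithm cannot be removed.

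**Claim:** *Let $n\ge2$, and let $\mu$ be the product of $n$ copies of the measure $e^{-t}dt$ on $[0,\infty)$. Consider the $1$-Lipschitz function*
$$f(x)=\min\{1,(\max_ix_i-\log n)_+\}.$$
*If $\|f-P\|_{L^1(\mu)}\le1/20$, then $\deg P\ge c\log n$.*

**Proof of the claim:** Put $\mathcal E=\{\max_ix_i\le\log n\}$. Then $\mu(\mathcal E)\ge1/4$, $f=0$ on $\mathcal E$, and $\mathbb Ef\ge1-e^{-1/e}>0.3$. Therefore
$$\mathbb EP-\mathbb E(P\mid\mathcal E)\ge0.25-0.2=0.05.\tag{15}$$
In particular, $d=\deg P\ge1$.

Every polynomial $F$ of degree at most $d$ satisfies $\|F\|_4\le C^d\|F\|_1$ with respect to any log-concave measure. This is in [DI2]. It also follows from the comparison lemma of [DI3], applied at the level $e^d\|F\|_1$. In particular, $\|P\|_2\le2C^d$.

Write $1_{\mathcal E}/\mu(\mathcal E)=\prod_i(1+h(x_i))$, where $h=(1-n1_{\{t>\log n\}})/(n-1)$ has mean zero. Let $h_d$ be the orthogonal projection of $h$ to the polynomials of degree at most $d$ in one variable. Then
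$$\|h_d\|_2^2\le2\int_{\log n}^\infty|h_d|\,e^{-t}dt\le2n^{-3/4}\|h_d\|_4,$$
whence $\|h_d\|_2\le2C^dn^{-3/4}$. When integrating against $P$, we may replace $h$ by $h_d$. So the left side of (15) is at most
$$\|P\|_2\bigl((1+\|h_d\|_2^2)^n-1\bigr)^{1/2}\le2C^d\bigl(\exp(4C^{2d}n^{-1/2})-1\bigr)^{1/2}.$$
This forces $d\ge c\log n$. $\square$

**Remarks:** The first theorem is false for $p=2$, already when $n=1$. For the measure $e^{-t}dt$ and a bump function $\psi$, the functions $e^{k/2}\psi(t-k)$ tend weakly to zero, while their norms and those of their derivatives stay constant. We do not know whether $p=2$ can be allowed if the right side is replaced by $\varepsilon$ times the Lipschitz constant of $f$.

The dependence on $\varepsilon$ has to be exponential. For the weight $e^{-|t|}$ on the line, the rate of approximation is $1/\log d$ and no better; see [PA1] and the survey [PA2]. So a degree of at least $e^{c/\varepsilon}$ is needed. We expect that $e^{C/\varepsilon}\log2n$ is enough, but our argument does not reach this.

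In high dimension, the Gaussian case is classical. Bizeul and Klartag treated products of two-sided exponential measures in [PA3]. In [PA4] they showed that the rate of polynomial approximation governs polynomial regression under log-concave measures. Kane, Klivans and Meka [PA5] allowed an arbitrary log-concave measure, but only functions of a few linear forms. For an arbitrary measure and an arbitrary Lipschitz function, we know of no earlier bound on the degree that grows more slowly than a power of $n$. Inequality (KLS) is the case of approximation by constants.

## Appendix: Proof of the lemma

For a compactly supported probability measure $\nu$, put $\Phi(z)=\log\int e^{\langle z,x\rangle}d\nu$, and let $\kappa_j=\nabla^j\Phi(0)$ be its cumulant tensors. We write $|\cdot|$ for the Hilbert–Schmidt norm of a tensor and $\kappa_j[u]$ for $\kappa_j(u,\dots,u)$. Recall that
$$\int\Bigl\langle u,\,x-\int x\,d\nu\Bigr\rangle^Md\nu=\sum_\pi\prod_{\beta\in\pi}\kappa_{|\beta|}[u].\tag{16}$$
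Here $\pi$ runs over the partitions of $\{1,\dots,M\}$ without singletons. There are at most $M^M$ of them.

The polynomials in Observation 1 and the evolution of cumulants in Observation 4 are tools taken from [KL2] and [KL3].

**Observation 1:** *If $\nu$ is log-concave with covariance at most $2I$, then, for every vector $u$ and every matrix $U$,*
$$|\kappa_j(u,\cdot)|\le(Cj)^j|u|\quad(j\ge2),\qquad|\kappa_j(U,\cdot)|\le(Cj)^j|U|\quad(j\ge3).$$

We may assume that $\nu$ is centered and $U$ is symmetric. Put $P_k(x)=\nabla_z^k\,e^{\langle z,x\rangle-\Phi(z)}\big|_{z=0}$. For a symmetric tensor $T$ and $k\ge1$, the polynomial $\langle T,P_k\rangle$ has mean zero, and its $i$-th partial derivative is $k\langle T(e_i,\cdot),P_{k-1}\rangle$. By (KLS) and induction,
$$\|\langle T,P_k\rangle\|_{L^2(\nu)}\le C^kk!\,|T| .$$
Consequently, the function $F(z)=\int fe^{\langle z,x\rangle-\Phi(z)}d\nu$ satisfies
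$$|\nabla^kF(0)|\le C^kk!\sqrt{\operatorname{Var}_\nu f}\qquad(k\ge1).$$
For $f=\langle u,x\rangle$ we have $F=\langle u,\nabla\Phi\rangle$, which gives the first estimate.

For $f=\langle Ux,x\rangle$ we have $\operatorname{Var}_\nu f\le C|U|^2$ by (KLS), and
$$F=\langle U,\nabla^2\Phi\rangle+\langle U\nabla\Phi,\nabla\Phi\rangle .$$
The $k$-th derivative of the last term at $0$ is a sum of at most $2^k$ tensors. Up to the order of indices, each is obtained by applying to $U$ the tensor product of the maps $u\mapsto\kappa_{a+1}(u,\cdot)$ and $u\mapsto\kappa_{k-a+1}(u,\cdot)$, where $1\le a<k$. The first estimate bounds these maps, and the second estimate follows. $\square$

**Observation 2:** *Let $W$ be a Brownian motion in $\mathbb R^n$. Let $J_1(t),\dots,J_n(t)$ be adapted $n_1\times n_2$ matrices with $\|\sum J_lJ_l^*\|\le\sigma^2$ and $\|\sum J_l^*J_l\|\le\sigma^2$. Then*
$$\mathbb E\Bigl\|\sum_l\int_0^tJ_l\,dW_l\Bigr\|\le\sigma\sqrt{2t\log(n_1+n_2)}.$$

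This is the usual non-commutative Khinchin inequality. Let $\mathcal M_t$ be the symmetric block matrix that has the integral and its transpose off the diagonal. The second derivative of $\operatorname{tr}e^{\lambda\mathcal M}$ in a symmetric direction $K$ is at most $\lambda^2\operatorname{tr}(K^2e^{\lambda\mathcal M})$. So Itô's formula gives $\mathbb E\operatorname{tr}e^{\lambda\mathcal M_t}\le(n_1+n_2)e^{\lambda^2\sigma^2t/2}$. Apply Jensen's inequality and optimize in $\lambda$. $\square$

We shall use this for $J_l=\kappa_j(e_l,\cdot)$ with $j\ge3$, regarded as an $n\times n^{j-2}$ matrix. The two estimates of Observation 1 say exactly that the two hypotheses hold with $\sigma=(Cj)^j$.

**Observation 3:** *There is a symmetric set $\mathcal Z$ in the unit ball, with $\log|\mathcal Z|\le M^{CM}\log2n$, such that*
$$\|\langle u,X\rangle\|_M\le6\sqrt M\,|u|+C_1M\max_{v\in\mathcal Z}\langle v,u\rangle\qquad(u\in\mathbb R^n).$$

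Let $\kappa_j$ be the cumulants of $\mu$. Let $[u]$ be the largest of the operator norms of the $n\times n^{j-2}$ matrices $\kappa_j(u,\cdot)$, $3\le j\le M$. This is a seminorm, and $\mathbb E[G]\le M^{CM}\sqrt{\log2n}$ by Observation 2.

Let $|u|=1$. If $[u]\le M^{-M}$, then the pairings contribute at most $M^{M/2}$ to (16), and all the other partitions together contribute at most $1$. If $[u]>M^{-M}$, we use the bound $\|\langle u,X\rangle\|_M\le C_1M$ from (3). So, for all $u$,
$$\|\langle u,X\rangle\|_M\le2\sqrt M\,|u|+C_1M^{M+1}[u].$$

Let $\mathcal K$ and $\mathcal K'$ be the convex sets with support functions $\|\langle u,X\rangle\|_M$ and $C_1M^{M+1}[u]$. The last inequality says that $\mathcal K$ lies in the $2\sqrt M$-neighborhood of $\mathcal K'$. By Sudakov's inequality, the logarithm of the number of unit balls needed to cover $\mathcal K'$ is at most
$$C\Bigl(\mathbb E\sup_{x\in\mathcal K'}\langle G,x\rangle\Bigr)^2\le M^{CM}\log2n .$$
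Hence $\mathcal K$ is covered by the same number of balls of radius $2(2\sqrt M+1)\le6\sqrt M$ with centers in $\mathcal K$. These centers have length at most $C_1M$. Divide them by $\pm C_1M$ to obtain $\mathcal Z$. $\square$

**Observation 4:** *If $s\ge M^{CM}\log2n$, then, with probability at least $3/4$,*
$$\bigl\|\langle u,x-b(Y)\rangle\bigr\|_{L^M(\mu^Y)}\le\|\langle u,X\rangle\|_M+|u|\qquad\text{for all }u\in\mathbb R^n .$$

We use Eldan's stochastic localization [HF4]; see also [HF5]. Let $\widetilde W$ be a Brownian motion independent of $X$, and let $\nu_t$ be the conditional law of $X$ given $tX+\widetilde W_t$. Then $\nu_t$ is log-concave, $\nu_0=\mu$, and $\nu_{1/s}$ is distributed as $\mu^Y$. Moreover, for some Brownian motion $W$ and every bounded $h$,
$$d\int h\,d\nu_t=\bigl\langle\operatorname{Cov}_{\nu_t}(h,x),dW_t\bigr\rangle .$$
Taking $h=e^{\langle z,x\rangle}$ and applying Itô's formula, we get
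$$d\Phi_t(z)=\bigl\langle\nabla\Phi_t(z)-\nabla\Phi_t(0),dW_t\bigr\rangle-\tfrac12\bigl|\nabla\Phi_t(z)-\nabla\Phi_t(0)\bigr|^2dt .$$
Comparison of Taylor coefficients gives $d\kappa_j^t=\kappa^t_{j+1}(dW_t,\cdot)-\rho_j^t\,dt$, where
$$\rho_j^t[u]=\frac12\sum_{a=1}^{j-1}\binom ja\bigl\langle\kappa^t_{a+1}(u^{\otimes a},\cdot),\,\kappa^t_{j-a+1}(u^{\otimes(j-a)},\cdot)\bigr\rangle .$$

Let $\tau$ be the smaller of $1/s$ and the first time at which $\|\operatorname{Cov}\nu_t\|=2$. Up to time $\tau$, Observation 1 bounds the drift and Observation 2 bounds the martingale part. So the quantity
$$\Theta=\max_{2\le j\le M}\ \max_{|u|=1}\bigl|\kappa_j^\tau[u]-\kappa_j^0[u]\bigr|$$
satisfies
$$\mathbb E\Theta\le M^{C'M}\Bigl(\sqrt{\frac{\log2n}s}+\frac1s\Bigr).$$
By (16) and Observation 1, the $M$-th centered moments of $\nu_\tau$ and $\nu_0$ in any unit direction differ by at most $M^{C''M}\Theta$. Here $C'$ and $C''$ are absolute constants.

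If the constant in the assumption on $s$ is large enough, then $M^{C''M}\Theta<1$ with probability at least $3/4$. On this event, the case $j=2$ shows that $\|\operatorname{Cov}\nu_\tau\|<2$, so $\tau=1/s$. The $M$-th moments then differ by at most $1$, which proves the observation. $\square$

Observations 3 and 4 together give (5), and the lemma is proved.

## Related Literature

**Dimension-free inequalities for polynomials**

**DI1.** J. Bourgain, *On the distribution of polynomials on high dimensional convex sets*, Lecture Notes in Math. **1469** (1991), 127–137.

**DI2.** A. Carbery and J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. **8** (2001), 233–248.

**DI3.** F. Nazarov, M. Sodin and A. Volberg, *The geometric Kannan–Lovász–Simonovits lemma, dimension-free estimates for volumes of sublevel sets of polynomials, and distribution of zeroes of random analytic functions*, arXiv preprint (2001).

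**The Kannan–Lovász–Simonovits inequality**

**KL1.** R. Kannan, L. Lovász and M. Simonovits, *Isoperimetric problems for convex bodies and a localization lemma*, Discrete Comput. Geom. **13** (1995), 541–559.

**KL2.** Z. Song and X. Zhang, *An $O(1)$ bound for the KLS constant*, arXiv:2610.01447.

**KL3.** P. Bizeul, B. Klartag and J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.

**KL4.** K. Balasubramanian and S. Kasiviswanathan, *A dimension-free bound on the Poincaré constant of isotropic log-concave measures*, arXiv:2610.07728.

**Heat flow and localization**

**HF1.** B. Klartag and E. Putterman, *Spectral monotonicity under Gaussian convolution*, Ann. Fac. Sci. Toulouse Math. **32** (2023).

**HF2.** L. Escauriaza, C. Kenig, G. Ponce and L. Vega, *Hardy's uncertainty principle, convexity and Schrödinger evolutions*, J. Eur. Math. Soc. **10** (2008), 883–907.

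**HF3.** D. Bakry and M. Ledoux, *Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator*, Invent. Math. **123** (1996), 259–281.

**HF4.** R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. **23** (2013), 532–569.

**HF5.** B. Klartag and J. Lehec, *Isoperimetric inequalities in high-dimensional convex sets*, Bull. Amer. Math. Soc. **62** (2025).

**Polynomial approximation**

**PA1.** G. Freud, A. Giroux and Q. I. Rahman, *Sur l'approximation polynomiale avec poids $\exp(-|x|)$*, Canad. J. Math. **30** (1978), 358–372.

**PA2.** D. Lubinsky, *A survey of weighted polynomial approximation with exponential weights*, Surv. Approx. Theory **3** (2007), 1–105.

**PA3.** P. Bizeul and B. Klartag, *Polynomial approximation in $L^2$ of the double exponential via complex analysis*, arXiv preprint (2025).

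**PA4.** P. Bizeul and B. Klartag, *Entropy and learning of Lipschitz functions under log-concave measures*, arXiv preprint (2025).

**PA5.** D. Kane, A. Klivans and R. Meka, *Learning halfspaces under log-concave densities: polynomial approximations and moment matching*, Proceedings of COLT (2013).
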